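\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mor}{\mathrm{Mor}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{The motivic circle method in the dimension topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

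\begin{abstract}
Bilu and Browning found an asymptotic formula for the class of the space of rational curves on a smooth hypersurface of degree $d$ in $n>2^d(d-1)$ variables. Their error term is measured by Hodge-theoretic weights. We prove the formula in the finer dimension topology on rational Chow motives, with a number of variables that is cubic in $d$. In the Hodge realisation of this topology $n>d^2$ variables suffice, and we show that this threshold is optimal up to an additive constant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\in\CC[x_1,\dots,x_n]$ be a non-singular form of degree $d\geq3$, with zero locus $Z\subset\PP^{n-1}$. Write $P_j$ for the space of polynomials in $t$ of degree at most $j$. The variety
$$
M_e=\{g\in P_e^n: f(g)=0\}
$$
has expected dimension $\mu(e)=n(e+1)-(de+1)$. Its class in $\M=K_0(\mathrm{Var}_\CC)[\LL^{-1}]$ is a geometric counterpart of the counting functions of Birch \cite{Birch} and Lee \cite{Lee}. Bilu and Browning \cite[Theorem 1.1]{BB} proved that
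\begin{equation}\label{eq:main}
[M_e]=\LL^{\mu(e)}\bigl(\mathfrak S(f)\,\sigma_\infty(f)+R_e\bigr)
\end{equation}
for $n>2^d(d-1)$, where the weight of $R_e$ tends linearly to $-\infty$. Here
$$
\mathfrak S(f)=\sum_{i\geq0}S_i(f)\LL^{-ni},\qquad
\sigma_\infty(f)=\lim_{N\to\infty}\LL^{-N(n-1)}[\Lambda_N].
$$
The variety $\Lambda_N$ parameterises zeros of $f$ modulo $t^N$. The class $S_i(f)$ is the motivic exponential sum with phase $\res(h_1f(g)/h_2)$, taken over $g\in P_{i-1}^n$, monic $h_2$ of degree $i$, and $h_1\in P_{i-1}$ coprime to $h_2$. The series $\mathfrak S(f)$ is the expansion of a motivic Euler product \cite[Section 6]{BB}.

Burel \cite{Burel} has extended this result to curves of any genus with jet conditions, using the same topology and the same number of variables. For point counts over large finite fields, Hase-Liu has developed ideas of Pugin \cite{Pugin} and Sawin \cite{Sawin} to reach $n>2d(d-1)$ for non-singular forms \cite{HL1}, and $n>2d$ in Waring's problem \cite{HL2}.

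Weights, like point counts, are a coarse measure of the error. The usual topology on $\M$ is defined by dimension, and an element of very negative weight need not have small dimension. We shall compare three functions of $a\in\M$.
\begin{itemize}
\item The \emph{weight} $w(a)$ is the largest value of $p+q$ over the Hodge types $(p,q)$ of the simple Hodge structures that occur in the Hodge realisation of $a$.
\item The \emph{Hodge dimension} $\lambda(a)$ is the largest value of $p$ over the same types.
\item The \emph{motivic dimension} $\delta(a)$ is defined through the image of $a$ in the Grothendieck ring of Chow motives with rational coefficients \cite{GS}. It is the infimum of those $c$ for which this image is an integer combination of direct summands of motives $h(Y)\otimes\LL^i$, with $Y$ smooth and projective, $i\in\ZZ$ and $\dim Y+i\leq c$.
\end{itemize}
They may take the value $-\infty$, and they satisfy
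$$
\tfrac12w(a)\leq\lambda(a)\leq\delta(a)\leq\dim a.
$$
Each defines a multiplicative filtration, and hence a separated completion of $\M$. We say that \eqref{eq:main} \emph{holds for} one of these functions if $\mathfrak S(f)$ and $\sigma_\infty(f)$ converge in its completion and $R_e\to0$ there. Our main result is the following.

\begin{theorem}\label{t:chow}
Let $f$ be a non-singular form of degree $d\geq3$. Assume that either
\begin{enumerate}
\item[(a)] $n\geq(d+1)(d+2)(4d+1)$; or
\item[(b)] $f$ is a sum of two forms in disjoint sets of at least $2(d+1)(4d+1)$ variables.
\end{enumerate}
Then \eqref{eq:main} holds for $\delta$, and for every $e\geq1$ we have
$$
\delta(R_e)\leq-1-\left\lfloor\frac e3\right\rfloor.
$$
\end{theorem}

For $d\geq9$, condition (a) is weaker than $n>2^d(d-1)$. Fewer variables are needed in the Hodge realisation.

\begin{theorem}\label{t:hodge}
Let $f$ be a non-singular form of degree $d\geq3$, let $e\geq1$ and put $k=\lfloor e/(d+1)\rfloor$. If $n>d^2$, then \eqref{eq:main} holds for $\lambda$, and
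$$
\lambda(R_e)\leq-\frac{n-d^2}{d}(k+1).
$$
If $n>2d$, then \eqref{eq:main} holds for $w$, and $w(R_e)\leq-(n-2d)(k+1)$.
\end{theorem}

The proof of Theorem \ref{t:chow} does not use Weyl differencing. Through every $g$ we find a plane, defined over $\CC[t]$, along which $f$ is affine-linear. Translation along these planes cancels the minor arcs outside a locus of large codimension. The planes cannot be chosen canonically, but they form a proper family, and this is enough for motives with rational coefficients. Osculating linear spaces were used to study Chow groups of hypersurfaces by Esnault, Levine and Viehweg \cite{ELV} and by Otwinowska \cite{Otw}, and Chatzistamatiou \cite{Chatz} used linear spaces to split their motives. Ruled surfaces play a related role in work of de Jong and Starr \cite{dJS1}.

Section \ref{s:circle} sets up the method. Sections \ref{s:hodge}--\ref{s:planes} contain the estimates for exponential sums, which are applied to the major and minor arcs in Sections \ref{s:major} and \ref{s:minor}.

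\subsection*{Motivic Manin--Peyre}
Peyre \cite[Question 5.4]{Peyre} asked whether the normalised classes of the spaces $\Mor_e(\PP^1,Z)$ of degree $e$ morphisms converge. By \cite[Lemma 8.1]{BB},
$$
(\LL-1)[\Mor_e(\PP^1,Z)]=[M_e]-(\LL+1)[M_{e-1}]+\LL[M_{e-2}].
$$
We therefore obtain the following consequence.

\begin{cor}
Under the hypotheses of Theorem \ref{t:chow}, we have
$$
\lim_{e\to\infty}\LL^{-\mu(e)}[\Mor_e(\PP^1,Z)]
=\frac{(1-\LL^{d-n})(1-\LL^{d-n+1})}{\LL-1}\,\mathfrak S(f)\,\sigma_\infty(f)
$$
in the dimension topology on rational Chow motives. The same is true for $\lambda$ if $n>d^2$, and for $w$ if $n>2d$.
\end{cor}

\subsection*{The number of variables}
If $n\leq2d-2$, the Fermat form vanishes on a vector space of dimension $\lfloor n/2\rfloor>n-d$, and \eqref{eq:main} fails even for $w$. The finer topologies have a much higher threshold, as we prove in Section \ref{s:div}.

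\begin{theorem}\label{t:div}
Assume that $34d\leq n\leq d^2-10$ and $n\equiv d\bmod 2$, and let $f$ be very general. Then neither $\LL^{-\mu(e)}[M_e]$ nor $\LL^{-\mu(e)}[\Mor_e(\PP^1,Z)]$ converges for $\lambda$. In particular, neither converges for $\delta$ or in the dimension topology of $\M$.
\end{theorem}

This applies to $n=d^2-10$ for every $d\geq35$. The obstruction is suggested by Starr's calculation \cite{Starr} of the canonical class of the space of rational curves.

It is natural to expect Theorem \ref{t:chow} to hold for all $n>d^2$. We have not proved this, and we reach the quadratic order of magnitude only in case (b). Nor do we claim convergence in the dimension topology of $\M$ itself. Our argument needs rational coefficients, and the stable irrationality of very general hypersurfaces of degree at least four \cite{BBPZ,Hot} makes the stronger statement doubtful.

\section{The motivic circle method}\label{s:circle}

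\subsection{Approximation by divisors}
We describe rational approximation in the language of \cite{HL1}. Identify $P_j$ with $H^0(\PP^1,\mathcal O(j))$, so that $P_j=0$ for $j<0$. An effective divisor $D$ of degree $m$ on $\PP^1$, with equation $q\in P_m$, \emph{kills} $\beta\in P_j^\vee$ if $\beta(qP_{j-m})=0$. Let $\deg\beta$ be the least degree of such a divisor.

Coprime binary forms of degrees $m_1$ and $m_2$ generate all forms of degree at least $m_1+m_2-1$. Hence if $D$ and $D'$ kill $\beta$ and $\deg D+\deg D'\leq j+1$, then their greatest common divisor kills $\beta$. When $2\deg\beta\leq j+1$, there is therefore a unique divisor of degree $\deg\beta$ that kills $\beta$. We call it the \emph{conductor}. For a constructible set $\BB$ of divisors of degree $m$, and $j\geq2m-1$, let $A_j(\BB)\subset P_j^\vee$ be the set of functionals with conductor in $\BB$.

\subsection{Major and minor arcs}
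We write $[T,G]$ for the class of a variety with exponential, as in \cite[Section 2]{BB}. Let $F:Y\to W$ be a morphism to a vector space and let $A\subset W^\vee$ be a constructible cone. Put
$$
S(A,Y)=[A\times Y,G],\qquad G(\alpha,y)=\alpha(F(y)).
$$
Suppose that $0\notin A$, and let $H\subset\PP A\times Y$ be the zero locus of $G$. Summing along the lines of $A$ gives
\begin{equation}\label{eq:cone}
S(A,Y)=\LL[H]-[\PP A\times Y],\qquad
(1-\LL)S(A,Y)=[A\times Y]-\LL[G^{-1}(0)].
\end{equation}
Thus all our sums lie in $\M$.

Unless we say otherwise, $V=P_e^n$ and $F(g)=f(g)\in P_{de}$. By orthogonality,
$$
[M_e]=\LL^{-de-1}S(P_{de}^\vee,V)=N_{\rm major}+N_{\rm minor},
$$
where the two terms are the contributions of $\deg\alpha<m$ and $\deg\alpha\geq m$. With $k=\lfloor e/(d+1)\rfloor$, we choose the cut-off $m$ and a saving $\eta$ according to the function $\nu$ under consideration:
$$
\begin{array}{c|c|c|c}
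\nu&\text{hypothesis}&m&\eta\\ \hline
\delta&\text{(a) or (b)}&1+\lfloor e/3\rfloor&1+\lfloor e/3\rfloor\\
\lambda&n>d^2&dk+1&(n/d-d)(k+1)\\
w&n>2d&dk+1&(n-2d)(k+1)
\end{array}
$$
The next two results hold in each of the three cases.

\begin{prop}\label{p:major}
Both $\mathfrak S(f)$ and $\sigma_\infty(f)$ converge for $\nu$, and
$$
\nu\bigl(\LL^{-\mu(e)}N_{\rm major}-\mathfrak S(f)\sigma_\infty(f)\bigr)\leq-\eta.
$$
\end{prop}

\begin{prop}\label{p:minor}
We have $\nu(\LL^{-\mu(e)}N_{\rm minor})\leq-\eta$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{t:chow} and \ref{t:hodge}]
The error $R_e$ is the sum of the two quantities just estimated.
\end{proof}

\section{A general exponential sum bound}\label{s:hodge}

\subsection{Non-singular leading forms}
We begin with a Hodge-theoretic version of the estimates of Deligne and Katz \cite{Katz}, which keeps track of the Hodge filtration.

\begin{prop}\label{p:deligne}
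Let $F:\A^N\to W$ be given by forms of degree $d\geq2$, let $A\subset W^\vee\setminus0$ be a constructible cone, and let $\kappa\geq3$. Assume that for each $\alpha\in A$ the form $\alpha\circ F$ is non-singular on some linear subspace of dimension $\kappa$. Then
$$
w\bigl(\LL^{-N}S(A,\A^N)\bigr)\leq2\dim A-\kappa,\qquad
\lambda\bigl(\LL^{-N}S(A,\A^N)\bigr)\leq\dim A-\kappa/d.
$$
\end{prop}

\begin{proof}
Non-singularity is an open condition. After partitioning $A$, we may assume that one subspace $E$ serves for all $\alpha$, and that $A\to\PP A$ has a section. Choose a complement $E'$ to $E$ and put $T=\PP A\times E'$. The variety $H$ in \eqref{eq:cone} is a family of affine hypersurfaces in $E$ over $T$. Let $\overline H\subset\PP^\kappa\times T$ be the family of their closures. The family $H_\infty$ of sections at infinity is smooth over $T$, and
\begin{equation}\label{eq:prim}
S(A,\A^N)=\LL\bigl([\overline H]-[\PP^{\kappa-1}\times T]\bigr)
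-\LL\bigl([H_\infty]-[\PP^{\kappa-2}\times T]\bigr).
\end{equation}

By the primitive cohomology of a projective hypersurface we mean the cokernel of restriction from the ambient space. We claim that, for every fibre of either family, its Hodge types satisfy
\begin{equation}\label{eq:types}
p+q\leq\kappa,\qquad p\leq\kappa-\kappa/d.
\end{equation}
By Griffiths' description, a smooth hypersurface of degree $d$ in $\PP^r$ has primitive types with $p+q=r-1$ and $p\leq r-(r+1)/d$. This deals with a fibre $Y_\infty$ of $H_\infty$, even after a Tate twist by $-1$.

The corresponding fibre $Y$ of $\overline H$ is smooth along $Y_\infty$, so its singularities are isolated. By weak Lefschetz it has no primitive cohomology below degree $\kappa-1$. The vanishing cycles of a smoothing lie in degree $\kappa-1$, so $H^{\kappa-1}(Y)$ injects into the limit mixed Hodge structure. The Hodge filtration of the latter has the same dimensions as that of a smooth hypersurface, and $H^{\kappa-1}(Y)$ has weights at most $\kappa-1$. Finally, $Y\setminus Y_\infty$ is affine of dimension $\kappa-1$, so the Gysin map $H^{i-2}(Y_\infty)(-1)\to H^i(Y)$ is onto for $i\geq\kappa$. This proves \eqref{eq:types}.

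Stratify $T$ by smooth varieties on which the primitive cohomology forms admissible variations of mixed Hodge structure. Taking cohomology with compact support over a stratum raises $p$ by at most $\dim T$ and the weight by at most $2\dim T$ (see \cite{Saito}). Since $\dim T=\dim A-1+N-\kappa$, the result follows from \eqref{eq:prim}.
\end{proof}

\begin{cor}\label{c:ci}
Suppose that $W^\vee\setminus0$ is partitioned into finitely many cones $A$ as in Proposition \ref{p:deligne}, with parameters $\kappa_A\geq2\dim A$. Then $F^{-1}(0)$ has codimension $\dim W$. If all these inequalities are strict, it is irreducible.
\end{cor}

\begin{proof}
By orthogonality, $\LL^{\dim W-N}[F^{-1}(0)]-1$ has weight at most $0$, and negative weight in the strict case. The top weight part of the class of a variety records its dimension and its number of components of that dimension. Moreover, every component of $F^{-1}(0)$ has codimension at most $\dim W$.
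\end{proof}

\subsection{Restriction to multiples of a polynomial}
We find subspaces for Proposition \ref{p:deligne} by means of the following fact.

\begin{lemma}\label{l:wronski}
Let $U\subset P_N^\vee$ be a subspace and let $0\leq r\leq N$. For general $x\in\CC$, the map $U\to P_r^\vee$ given by $\alpha\mapsto\alpha((t-x)^{N-r}\,\cdot\,)$ has maximal rank.
\end{lemma}

\begin{proof}
Identify $\alpha$ with the polynomial $x\mapsto\alpha((t-x)^N)$. The map then takes a polynomial to its $r$-jet at $x$, and the Wronskian of a basis of $U$ is non-zero.
\end{proof}

\begin{prop}\label{p:hodge}
Let $k\geq0$ with $(d+1)k\leq e$, and let $A\subset P_{de}^\vee$ be a constructible cone on which $\deg\alpha>dk$. Put $s=\LL^{-\dim V}S(A,V)$. Then $w(s)\leq-(n-2d)(k+1)$ if $n>2d$, and $\lambda(s)\leq-(n/d-d)(k+1)$ if $n>d^2$.
\end{prop}

\begin{proof}
For $0\leq r\leq e$, let $\Omega_r\subset P_{dr}^\vee$ be the open set of $\beta$ for which $\beta(f(g))$ is non-singular on $P_r^n$. It is non-empty, since it contains the sum of the evaluations at $r+1$ distinct points. Call $\alpha$ \emph{$r$-good} if $\alpha(h^d\,\cdot\,)\in\Omega_r$ for some $h\in P_{e-r}$. In this case $\alpha\circ F$ is non-singular on $hP_r^n$, which has dimension $n(r+1)$.

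The closed cone of functionals that are not $r$-good has dimension at most $dr$. Indeed, suppose that it has a larger component, and apply Lemma \ref{l:wronski} to the tangent space at a smooth point. For $h=(t-x)^{e-r}$ with $x$ general, the map $\alpha\mapsto\alpha(h^d\,\cdot\,)$ from this component to $P_{dr}^\vee$ is dominant. Its image then meets $\Omega_r$, which is a contradiction.

Next, every $\alpha\in A$ is $k$-good. Since $\deg\alpha>dk$, the map $p\mapsto\alpha(p\,\cdot\,)$ embeds $P_{dk}$ in $P_{d(e-k)}^\vee$. As $dk\leq e-k$, Lemma \ref{l:wronski} shows that
$$
P_{dk}\to P_{e-k}^\vee,\qquad p\mapsto\alpha(ph^{d-1}\,\cdot\,)
$$
is injective for $h=(t-x)^{e-k}$ and general $x$. Up to a factor $d$, its transpose is the differential of $h\mapsto\alpha(h^d\,\cdot\,)$. The latter map is therefore dominant, and its image meets $\Omega_k$.

Now partition $A$ according to the largest $r\in[k,e]$ for which $\alpha$ is $r$-good. The piece indexed by $r$ has dimension at most $d(r+1)$, this being trivial for $r=e$. It remains to apply Proposition \ref{p:deligne} with $\kappa=n(r+1)$.
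\end{proof}

On taking $k=0$ we see, as in Corollary \ref{c:ci}, that $M_e$ is irreducible of dimension $\mu(e)$ for $n>2d$.

\section{The dimension function}\label{s:dim}

We need to pass to direct summands, and so we lift our sums to a category. We use constructible motives with rational coefficients and their six operations \cite[Chapters 14 and 15]{CD}. Write $K\{i\}=K(-i)[-2i]$, and let $p_T$ be the structure morphism of a variety $T$. Let $\DD_c$ be the thick subcategory of motives over $\CC$ generated by the objects $p_{T!}\one\{i\}$ with $\dim T+i\leq c$. By resolution of singularities, it is generated by those with $T$ smooth and projective.

We use the following theorem of Bondarko \cite[Sections 4.3, 5.2 and 5.3]{Bon}. Suppose that an idempotent complete triangulated category is generated, as a thick subcategory, by an additive subcategory $\mathscr H$ with $\mathrm{Hom}(K,K'[i])=0$ for $K,K'\in\mathscr H$ and $i>0$. Then its Grothendieck group is that of the idempotent completion of $\mathscr H$.

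Chow motives satisfy this vanishing condition. Thus every constructible motive over $\CC$ has a class in the Grothendieck ring of Chow motives, and the class of $p_{T!}\one\{i\}$ is the image of $\LL^i[T]$. Applying the theorem to $\DD_c$, we see that $\delta(a)\leq c$ whenever the image of $a$ is the class of an object of $\DD_c$.

Let $\mathcal J=j_*\one$, where $j:\GG_m\to\A^1$ is the inclusion. This is the kernel of Laumon's homogeneous Fourier transform \cite{Laumon}. For a variety $T$ with a function $G$, define
$$
\Phi(T)=p_{T!}G^*\mathcal J.
$$
A variety over $T$ is given the function pulled back from $T$.

\begin{lemma}\label{l:phi}
The following properties hold.
\begin{enumerate}
\item For closed $T'\subset T$ there is a distinguished triangle $\Phi(T\setminus T')\to\Phi(T)\to\Phi(T')$.
\item The object $\Phi(T)$ lies in $\DD_{\dim T+1}$ and has class $[T]-\LL[G^{-1}(0)]$.
\item If $\GG_a$ acts on $T$ with $G(s\cdot x)=G(x)+s$, then $\Phi(T)=0$.
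\item Let $\pi:I\to B$ be projective and surjective, with $B$ smooth and connected and with generic fibre of dimension $\rho$. For any morphism $T\to B$, the object $\Phi(T)\{\rho\}$ is a direct summand of $\Phi(T\times_BI)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is localisation. Part (2) follows from the triangle $i_*\one\{1\}\to\one\to\mathcal J$, where $i$ is the inclusion of the origin. By homotopy invariance, its first map becomes an isomorphism after applying $p_{\A^1!}$, whence $p_{\A^1!}\mathcal J=0$. In (3) we have $T\simeq G^{-1}(0)\times\A^1$, with $G$ the second projection, and the K\"unneth formula applies.

For (4), let $\xi$ be a relatively ample class, and let $\tilde\pi:\tilde I\to B$ be a resolution of a dominant component of dimension $\dim B+\rho$. Consider
$$
\one_B\{\rho\}\longrightarrow\pi_*\one\{\rho\}\xrightarrow{\ \xi^\rho\ }\pi_*\one
\longrightarrow\tilde\pi_*\one\longrightarrow\one_B\{\rho\}.
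$$
The last arrow is the trace map, which exists because $\tilde I$ and $B$ are smooth. The composite lies in $\mathrm{End}(\one_B)=\QQ$ and equals the degree of $\xi^\rho$ on a general fibre of $\tilde\pi$. This is positive, so $\one_B\{\rho\}$ is a summand of $\pi_*\one$. We conclude by proper base change and the projection formula.
\end{proof}

The identity $a=\LL^{-N}a+(\LL^{-1}+\dots+\LL^{-N})(\LL-1)a$, with $N\to\infty$, gives $\delta(a)\leq\delta((\LL-1)a)-1$. Hence \eqref{eq:cone} and part (2) yield
\begin{equation}\label{eq:criterion}
\Phi(A\times Y)\in\DD_{c+1}\quad\Longrightarrow\quad\delta(S(A,Y))\leq c.
\end{equation}

\section{Osculating planes}\label{s:planes}

\subsection{A flatness result}
Let $0\leq b\leq e/3$ and $a=e-b$. For $g\in V$ and $v_1,\dots,v_s\in P_a^n$, write
$$
f(g+y_1v_1+\dots+y_sv_s)=\sum_{|J|\leq d}f_Jy^J,\qquad f_J\in P_{de-|J|b}.
$$
The proof of the next result uses a degeneration with convex weights. A similar device is applied to Jacobian ideals in \cite{HL1}.

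\begin{lemma}\label{l:flat}
If $n\geq2(4d+1)\binom{d+s}{s}$, then the morphism
$$
\Psi=(f_J)_J:V\times(P_a^n)^s\to\prod_{|J|\leq d}P_{de-|J|b}
$$
is flat.
\end{lemma}

\begin{proof}
The coordinates of $\Psi$ are forms of degree $d$, so it suffices to show that $\Psi^{-1}(0)$ has the expected codimension. Put $v_0=g$, $e_0=e$ and $e_r=a$ for $r\geq1$. For $u=(r,i)$ with $0\leq i\leq e_r$, let $x_u\in\CC^n$ be the coefficient of $t^i$ in $v_r$. For a multiset $\omega$ of $d$ such indices, let $f_\omega$ be the symmetric multilinear form of $f$ evaluated at $(x_u)_{u\in\omega}$. The coefficient of $t^l$ in $f_J$ is a positive combination of those $f_\omega$ in which each $r\geq1$ occurs $J_r$ times and the indices $i$ add up to $l$.

Give $x_{(r,i)}$ the weight $i^2/e_r$, and perturb these weights slightly to break ties between multisets. Each coordinate of $\Psi$ now has a single term $f_\omega$ of least weight. Let $\mathcal N$ be the set of these $\omega$, one for each pair $(J,l)$. By semicontinuity of dimension under the associated torus action, it suffices to show that the equations $f_\omega=0$, for $\omega\in\mathcal N$, define a variety of codimension $\#\mathcal N$.

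Attach to $u=(r,i)$ the interval $I_u=[(2i-1)/e_r,(2i+1)/e_r]$. The intervals attached to the entries of any $\omega\in\mathcal N$ meet pairwise. Indeed, if $(2i-1)/e_r>(2i'+1)/e_{r'}$, then $i>0$ and $i'<e_{r'}$, and replacing $(i,i')$ by $(i-1,i'+1)$ lowers the weight. They therefore have a common point $\theta(\omega)$, and
$$
|2l-\theta(\omega)(de-|J|b)|\leq d.
$$
Since $e/a\leq3/2$, confining $\theta(\omega)$ to an interval of length $4/a$ leaves at most $4d+1$ values of $l$ for each $J$. Such an interval thus accounts for at most $K=(4d+1)\binom{d+s}{s}$ elements of $\mathcal N$.

Consider $G=\sum_{\omega\in\mathcal S}c_\omega f_\omega$, where $\varnothing\neq\mathcal S\subset\mathcal N$ and all $c_\omega\neq0$. Choose greedily $\omega_1,\dots,\omega_N\in\mathcal S$, with $N\geq\#\mathcal S/K$, whose points $\theta$ are more than $4/a$ apart. Intervals coming from different $\omega_i$ are disjoint. Hence the $\omega_i$ are disjoint, and no element of $\mathcal N$ has entries from two of them. Put $x_u=\zeta_uz_i$ for $u\in\omega_i$, with general scalars $\zeta_u$, and set all other $x_u$ equal to zero. Then $G$ becomes $\sum_{i\leq N}c_i'f(z_i)$ with all $c_i'\neq0$. This form is non-singular in $nN\geq2\#\mathcal S$ variables. Corollary \ref{c:ci}, applied to the partition by the support $\mathcal S$, completes the proof.
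\end{proof}

\subsection{Cancellation along planes}
We can now prove our main estimate. Put
$$
Y_j=\{g\in V:f(g)\in P_j\}.
$$

\begin{prop}\label{p:planes}
Assume the hypotheses of Theorem \ref{t:chow}. Let $1\leq m\leq1+e/3$ and $2m-1\leq j\leq de$. For any constructible set $\BB$ of effective divisors of degree $m$, we have
$$
\delta\bigl(S(A_j(\BB),Y_j)\bigr)\leq\dim V-(de-j)-m.
$$
\end{prop}

\begin{proof}
Denote the right-hand side by $c$. We first treat case (a), using Lemma \ref{l:flat} with $s=2$ and $b=m-1$. Let $I\subset V\times\PP(P_a^n)^2$ be defined by the conditions
\begin{equation}\label{eq:plane}
f(g+y_1v_1+y_2v_2)=f(g)+y_1f_{10}+y_2f_{01},\qquad f_{10},f_{01}\in P_{j-b}.
\end{equation}
These say that certain coordinates of $\Psi$ vanish. Their number $r$ satisfies
$$
r\leq\binom{d+2}{2}(de+1)<n(a+1).
$$
For each $g$ there is therefore a solution with $v_1=v_2\neq0$, and so $I\to V$ is surjective. By flatness, $I$ has pure dimension $\dim V+\rho$, where $\rho=2n(a+1)-2-r$. Write $I_Y=Y_j\times_VI$.

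After partitioning $\BB$, we may assume that it is smooth and connected, and that its divisors have a fixed pattern of multiplicities. We may also replace $A_j(\BB)$ by the variety $A$ of pairs $(D,\beta)$ in which $D\in\BB$ is the conductor of $\beta$, since this changes no classes. By \eqref{eq:criterion} and Lemma \ref{l:phi}(4), it suffices to prove that
\begin{equation}\label{eq:goal}
\Phi(A\times I_Y)\in\DD_{c+\rho+1},
\end{equation}
for the function $G=\beta(f(g))$. A second application of Lemma \ref{l:phi}(4) lets us replace $\BB$ by a finite \'etale cover on which the points of $D$ are labelled.

For $p\in P_b$, the translation $g\mapsto g+pv_1$ preserves \eqref{eq:plane}, fixes $f_{10}$ and $f_{01}$, and adds $pf_{10}\in P_j$ to $f(g)$. On the locus where $\beta(pf_{10})\neq0$, the formula
$$
g\longmapsto g+s\,\frac{pv_1}{\beta(pf_{10})}\qquad(s\in\GG_a)
$$
does not depend on the scaling of $v_1$. It defines an action that adds $s$ to $G$. The same is true for $v_2$ and $f_{01}$. Stratify by the first non-zero term among the $\beta(t^if_{10})$ and $\beta(t^if_{01})$, for $0\leq i\leq b$. Each stratum is preserved by the corresponding action, and so contributes zero, by Lemma \ref{l:phi}(3).

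We are left with the locus $\beta(f_{10}P_b)=\beta(f_{01}P_b)=0$. Now $P_b$ maps onto the sections over $D$, and $\beta$ has conductor $D$. The remaining condition therefore says that $D$ divides $f_{10}$ and $f_{01}$, viewed as forms of degree $j-b$. Let $I_0\subset\BB\times I_Y$ be defined by this condition, which does not involve $\beta$. We have shown that
$$
\Phi(A\times I_Y)\simeq\Phi(A\times_\BB I_0).
$$

For each subdivisor $D'\leq D$, let $L_{D'}\to\BB$ be the vector bundle, of rank $\deg D'$, of functionals killed by $D'$. It is stratified by the conductors $D''\leq D'$, and $A$ is the open stratum of $L_D$. By induction on $D'$ and Lemma \ref{l:phi}(1), it is enough to show that
$$
\Phi(L_{D'}\times_\BB I_0)\in\DD_{c+\rho+1}
$$
for every $D'$. Where $D'$ does not divide $f(g)\in P_j$, the function $G$ is a non-zero linear form on the fibres of $L_{D'}$. After a further stratification, Lemma \ref{l:phi}(3) shows that this locus contributes zero.

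For fixed $D$, the locus that remains in $I$ is obtained by imposing
$$
f(g)\in P_j,\qquad D'\mid f(g),\qquad D\mid f_{10},\qquad D\mid f_{01}.
$$
As $j-b\geq m$, these are $(de-j)+\deg D'+2m$ further independent linear conditions on the value of $\Psi$. We use flatness, and add the dimensions of $\BB$ and of the fibres of $L_{D'}$. The total dimension is at most
$$
m+\deg D'+\bigl(\dim V+\rho-(de-j)-\deg D'-2m\bigr)=c+\rho.
$$
Now \eqref{eq:goal} follows from Lemma \ref{l:phi}(2).

In case (b), let the two sets of variables have sizes $n_1$ and $n_2$, and take $v_i\in P_a^{n_i}$ in the $i$th set. All mixed coefficients $f_J$ vanish identically, and we omit them from $\Psi$. The resulting map is a product of two maps from Lemma \ref{l:flat} with $s=1$, followed by a linear surjection, so it is flat. Each $v_i$ is subject to at most $d(de+1)<n_i(a+1)$ homogeneous equations, so $I\to V$ is again surjective. The rest of the proof is unchanged, with $\rho=n(a+1)-2-r$.
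\end{proof}

\section{The motivic major arcs}\label{s:major}

We prove Proposition \ref{p:major}. Let $\BB_{i,l}$ be the set of divisors with degree $i$ on $\A^1$ and multiplicity $l$ at infinity. For $e\geq i+l$, put
$$
s_{i,l}=\LL^{-\dim V}S(A_{de}(\BB_{i,l}),V).
$$
A functional in $A_{de}(\BB_{i,l})$ is uniquely of the form
$$
P\longmapsto\res(h_1P/h_2)+\gamma(t^{-de}P).
$$
Here $(h_1,h_2)$ is as in the definition of $S_i(f)$, and $\gamma$ is a functional on $\CC[t^{-1}]/(t^{-l})$ that factors through no proper quotient ring. The linear map
$$
V\to(\CC[t]/(h_2))^n\times(\CC[t^{-1}]/(t^{-l}))^n,\qquad g\mapsto(g,t^{-e}g),
$$
is surjective. It follows that $s_{i,l}$ is independent of $e$, and that
$$
s_{i,l}=s_{i,0}s_{0,l},\qquad s_{i,0}=S_i(f)\LL^{-ni},\qquad
\sum_{l\leq N}s_{0,l}=\LL^{-N(n-1)}[\Lambda_N],
$$
the last identity being orthogonality. Since $m-1\leq e$, we have
$$
\LL^{-\mu(e)}N_{\rm major}=\sum_{i+l<m}s_{i,l}.
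$$

To estimate $s_{i,l}$ we may compute it with $e$ as large as we please. If $\nu=\delta$, Proposition \ref{p:planes} with $j=de$ gives $\delta(s_{i,l})\leq-(i+l)$. In the other two cases, Proposition \ref{p:hodge} applies with any $k\geq0$ such that $dk<i+l$. Thus $\nu(s_{i,l})\to-\infty$ as $i+l\to\infty$, and $\nu(s_{i,l})\leq-\eta$ for $i+l\geq m$. Hence $\mathfrak S(f)$ and $\sigma_\infty(f)$ converge, their product is $\sum_{i,l}s_{i,l}$, and the proposition follows. \qed

\section{The motivic minor arcs}\label{s:minor}

For $\nu=w$ and $\nu=\lambda$, Proposition \ref{p:minor} is Proposition \ref{p:hodge} with $A=\{\deg\alpha>dk\}$. We turn to $\nu=\delta$.

For $\alpha\in P_{de}^\vee$, let $\alpha_j$ be its restriction to $P_j$. If $D$ kills $\alpha_j$ then it kills $\alpha_{j-1}$. Moreover, $D$ kills $\alpha_{j-1}$ if and only if $D+\infty$ kills $\alpha_j$. Hence
$$
\deg\alpha_{j-1}\leq\deg\alpha_j\leq\deg\alpha_{j-1}+1.
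$$
We also have $\deg\alpha_{2m-1}\leq m$, since a linear map $P_m\to P_{m-1}^\vee$ has a kernel.

Partition the minor arcs according to the least $j\geq2m-1$ with $\deg\alpha_j\geq m$. For this $j$ we have $\deg\alpha_j=m$. By uniqueness of the conductor, the piece indexed by $j$ is exactly $\{\alpha:\alpha_j\in A_j(\BB_j)\}$. Here $\BB_{2m-1}$ consists of all effective divisors of degree $m$, and $\BB_j$, for $j\geq2m$, consists of those containing $\infty$. Summing over all extensions of $\alpha_j$, we obtain
$$
\LL^{-\mu(e)}N_{\rm minor}=\sum_{j=2m-1}^{de}\LL^{de-j-\dim V}S(A_j(\BB_j),Y_j).
$$
Every term has $\delta\leq-m$, by Proposition \ref{p:planes}. This completes the proof of Proposition \ref{p:minor}. \qed

\section{Divergence below the quadratic threshold}\label{s:div}

We prove Theorem \ref{t:div} by constructing a holomorphic form of large degree on a smooth projective model of $M_e$. Let $V^\circ\subset V$ be the set of tuples with no common zero on $\PP^1$.

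\subsection{The rank of the Hessian}

\begin{lemma}\label{l:rank}
Let $n\geq34d$ and $e\geq1$, and let $f$ be general. For all $g\in V^\circ$ and all $\alpha\in P_{de-2}^\vee$ with $\deg\alpha\geq e$, the bilinear form $\alpha(\nabla^2f(g)(h,h'))$ on $P_{e-1}^n$ has rank greater than $2de$.
\end{lemma}

\begin{proof}
Otherwise, a smooth variety of triples $(f,g,\alpha)$, on which the rank is constant and at most $2de$, dominates the space of forms. Fix a general point of it. By generic smoothness, each form $\phi$ of degree $d$ lifts to a tangent vector $(\phi,\dot g(\phi),\dot\alpha(\phi))$, which we choose to depend linearly on $\phi$.

For $0\leq i\leq2e$, let
$$
K_i=\{v\in P_{i-1}^n:\alpha(\nabla^2f(g)(v,P_{2e-1-i}^n))=0\},\qquad r_i=ni-\dim K_i.
$$
We have $K_i+tK_i\subset K_{i+1}$ and $K_i\cap tK_i=tK_{i-1}$ for $0<i<2e$, so $r_i$ is concave in $i$. Since $r_i=r_{2e-i}$, it follows that $r_i\leq r_e\leq2de$.

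Put $b=\lfloor(e-1)/5\rfloor$, so that $e\leq5(b+1)$. A subspace of $P_b^n$ of codimension at most $c(b+1)$ spans a space of dimension at least $n-c$ over $\CC(t)$. This applies to $K_{b+1}$ with $c=10d$. It also applies, with $c=6$, to the linear forms $\ell$ with coefficients in $P_b$ such that $\ell(g)=0$. With $s=n-10d-6$, we can therefore choose such forms $\ell_1,\dots,\ell_s$, and vectors $v_1,\dots,v_s\in K_{b+1}$, for which $\det(\ell_i(v_j))\neq0$.

The derivative of a family of symmetric forms of constant rank vanishes on the kernel. As $P_{e-1-b}v_i\subset K_e$, we obtain
\begin{equation}\label{eq:derivative}
\alpha\bigl(p\nabla^2\phi(g)(v_i,v_j)+p\nabla^3f(g)(\dot g(\phi),v_i,v_j)\bigr)
+\dot\alpha(\phi)\bigl(p\nabla^2f(g)(v_i,v_j)\bigr)=0
\end{equation}
for $p\in P_{2e-2-2b}$. For $\phi=\sum_{l\leq3b}t^l\phi_l$, define
$$
\dot g(\phi)=\sum_lt^l\dot g(\phi_l)\in P_{e+3b}^n,\qquad
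\dot\alpha(\phi)=\sum_l\dot\alpha(\phi_l)(t^l\,\cdot\,)\in P_{de-2-3b}^\vee.
$$
Then \eqref{eq:derivative} remains valid for $p\in P_{2e-2-5b}$.

Choose coordinates in which $g_1$ and $g_2$ have no common zero on $\PP^1$. Let $Q=\sum_{i\leq j}q_{ij}\ell_i\ell_j$, with $q_{ij}\in P_b$, and ask that $\dot g$ and $\dot\alpha$ vanish on the $d-1$ forms $Qx_1^lx_2^{d-2-l}$. This imposes at most $(d-1)(8n+5d)(b+1)$ linear conditions on $\binom{s+1}{2}(b+1)$ unknowns. For $n\geq34d$ there is a non-zero solution. Then $q=\nabla^2Q(v_i,v_j)\in P_{5b}$ is non-zero for some $i,j$. As $Q$ vanishes to second order at $g$, equation \eqref{eq:derivative} gives
$$
\alpha(q\,g_1^lg_2^{d-2-l}P_{2e-2-5b})=0\qquad(0\leq l\leq d-2).
$$
Since $2e-2-5b\geq e-1$, the spaces $g_1^lg_2^{d-2-l}P_{2e-2-5b}$ span $P_{de-2-5b}$. Thus $\deg\alpha\leq5b<e$, a contradiction.
\end{proof}

\subsection{Rational singularities}
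We use two known results. By Musta\c t\u a \cite{Mus}, a local complete intersection variety has rational singularities if all its jet schemes are irreducible. (This criterion was combined with the circle method by Glas and Hase-Liu \cite{GHL}.) By Elkik \cite{Elkik}, the fibres of a flat morphism have rational singularities on an open subset of the source; and if the base and the fibres have rational singularities, then so does the source.

\begin{lemma}\label{l:ev}
Under the hypotheses of Lemma \ref{l:rank}, evaluation at a point defines a flat morphism $\Mor_e(\PP^1,Z)\to Z$. Its fibres have dimension $(n-d)e$ and rational singularities.
\end{lemma}

\begin{proof}
We evaluate at infinity. Near $g$, the fibre is defined by the $de$ equations $f(g+h)=0$ in $P_{de-1}$, with $h\in P_{e-1}^n$. Let $C$ be the space of $\alpha\in P_{de-1}^\vee$ that vanish on $\nabla f(g)\cdot P_{e-1}^n$, and put $c=\dim C$. Since $\nabla f(g)$ has no zero on $\PP^1$, no divisor of degree at most $e$ kills a non-zero $\alpha\in C$. Thus $\alpha|_{P_{de-2}}$ has degree at least $e$, and Lemma \ref{l:rank} applies.

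Rescaling $h$ degenerates our equations to $de-c$ independent linear forms and $c$ quadratic forms $Q_1,\dots,Q_c$. On the kernel $E$ of the linear forms, every non-trivial combination of the $Q_r$ has rank at least $2de+1-2(de-c)=2c+1$. Let $Y\subset E$ be their zero scheme.

A non-trivial combination of the equations of a jet scheme of $Y$ has the shape $\res_{z=0}z^{-i}\sum_ra_r(z)Q_r(h(z))$, with $i\geq1$ and some $a_r(0)\neq0$. For given $i$, these combinations form a cone of dimension $ci$ and have rank at least $(2c+1)i$. By Corollary \ref{c:ci}, $Y$ and all its jet schemes are irreducible complete intersections. The locus where the Jacobian of the $Q_r$ drops rank has codimension at least $c+2$ in $E$, so $Y$ is reduced. Hence $Y$ has rational singularities. By Elkik's theorem, so does our fibre at $g$, and it has the expected dimension. The source is therefore Cohen--Macaulay, and flatness follows since $Z$ is smooth.
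\end{proof}

From now on $f$ is very general, so that Lemma \ref{l:ev} holds in every degree. Let $\mathcal K\subset\mathcal P$ be the Kontsevich stacks of unpointed genus zero stable maps of degree $e$ to $Z\subset\PP^{n-1}$. The stack $\mathcal P$ is smooth over the smooth stack $\mathfrak M$ of prestable genus zero curves, and $\mathcal K$ is cut out by a section of a vector bundle $\mathcal E$ of rank $de+1$.

The scheme of maps from a fixed tree of rational curves to $Z$ is built from $Z$ by successive base changes of evaluation morphisms. It therefore has the expected dimension and rational singularities. Consequently $\mathcal K\to\mathfrak M$ is flat, and $\mathcal K$ is a local complete intersection of dimension $\mu(e)-4$ with rational singularities. By flatness, maps with smooth domain are dense. Thus $M_e\cap V^\circ$ dominates $\mathcal K$, which is irreducible.

\subsection{A canonical form}
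Put $A=d^2-n$ and $B=n-d$. The dualising sheaf of $\mathcal K$ is the restriction of $\mathcal L=\omega_{\mathcal P}\otimes\det\mathcal E$. By \cite{Starr,dJS2},
\begin{equation}\label{eq:canonical}
c_1(\mathcal L)=\frac{Ae-B}{2e}\,\mathcal H+\sum_{1\leq k\leq e/2}\left(\frac{Bk(e-k)}{2e}-2\right)\Delta_k
\end{equation}
in $\Pic(\mathcal P)\otimes\QQ$. Here $\mathcal H$ is the closure of the divisor $\Res(g_1,g_2)=0$, and $\Delta_k$ is the boundary divisor with degrees $k$ and $e-k$.

The complement of the boundary is the quotient of $V^\circ$ by a connected group. Since $V\setminus V^\circ$ has codimension at least two, this quotient has torsion-free Picard group and no non-constant units. Hence $\Pic(\mathcal P)$ is torsion-free.

\begin{lemma}\label{l:form}
Under the hypotheses of Theorem \ref{t:div}, we have $H^0(\mathcal K,\omega_{\mathcal K})\neq0$ for all large $e$.
\end{lemma}

\begin{proof}
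For general $u_i\in\CC^n$, consider the arc $g_z=\sum_iz^{\max(k-i,0)}u_it^i$. One blow-up of $t=z=0$ turns it into a family of stable maps with smooth total space, so it meets $\Delta_k$ transversally at a general point. Let $\Theta$ be a homogeneous $\mathrm{SL}_2$-invariant polynomial on $V$ of degree $N$, and let $o_k(\Theta)$ be the order of $\Theta(g_z)$ in $z$. Each coordinate of $g_z$ has $k$ roots of order $z$. Therefore $o_k(\Res(g_1,g_2))=k^2$ and $o_k(\mathrm{Disc}(g_1))=k(k-1)$.

The rational function $\Theta^{2e}/\Res(g_1,g_2)^N$ shows that the closure $D_\Theta\subset\mathcal P$ of the divisor of $\Theta$ has class
$$
\frac N{2e}\,\mathcal H-\sum_k\left(o_k(\Theta)-\frac{Nk^2}{2e}\right)\Delta_k.
$$
If $N=Ae-B$, then \eqref{eq:canonical} becomes
\begin{equation}\label{eq:effective}
c_1(\mathcal L)=D_\Theta+\sum_k\left(o_k(\Theta)-\frac{Ak^2-Bk}{2}-2\right)\Delta_k.
\end{equation}

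Both $A$ and $B$ are even, and $A\geq10$. We may thus write $B=4(j+1)+2\varepsilon$ and $A=2a+2\varepsilon+8$, with $\varepsilon\in\{0,1\}$, $j\geq2$ and $a\geq0$. Let $(\,\cdot\,,\,\cdot\,)_i\in P_{2e-2i}$ denote the $i$th transvectant, and take
$$
\Theta=\Res(g_1,g_2)^a\,\mathrm{Disc}(g_1)^\varepsilon\,\Res\bigl((g_1,g_2)_1,(g_3,g_4)_j\bigr).
$$
For $e>j$ this is a non-zero invariant of degree $Ae-B$. The $i$th transvectant is a combination of products of derivatives of total order $i$. Along $g_z$ it therefore lies in the ideal $(t,z)^{\max(2k-i,0)}$. The order of a resultant is at least the local intersection multiplicity, whence
$$
o_k(\Theta)\geq ak^2+\varepsilon k(k-1)+(2k-1)(2k-j)=\frac{Ak^2-Bk}{2}+j.
$$
So the divisor in \eqref{eq:effective} is effective, and it defines a section of $\mathcal L$.

It remains to check that $\Theta$ does not vanish on $M_e$. The fibre over $0$ of the projection $M_e\to P_e^4$ is the analogous variety for a non-singular form in $n-4>2d$ variables. It has dimension $\mu(e)-4(e+1)$, so the projection is dominant, as required.
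\end{proof}

\begin{proof}[Proof of Theorem \ref{t:div}]
Let $e$ be large and put $\mu=\mu(e)$. As $\mathcal K$ has rational singularities, the section from Lemma \ref{l:form} gives a regular $(\mu-4)$-form on a resolution of $\mathcal K$. Pull it back to a smooth projective model $\tilde M$ of $M_e$. The resulting form is non-zero. It is regular, because this can be tested on a generically finite projective cover on which the rational map is a morphism. Hence $h^{\mu,4}(\tilde M)=h^{\mu-4,0}(\tilde M)\neq0$.

Varieties of dimension less than $\mu$ do not contribute to this Hodge number. The type $(0,4-\mu)$ thus has non-zero virtual multiplicity in $\LL^{-\mu}[M_e]$. It cannot occur in $\LL^{-\mu(e-1)}[M_{e-1}]$, since $4-\mu<-\mu(e-1)$. Therefore
$$
\lambda\bigl(\LL^{-\mu(e)}[M_e]-\LL^{-\mu(e-1)}[M_{e-1}]\bigr)\geq0
$$
for all large $e$, and the sequence diverges. The same argument applies to $\LL^{1-\mu(e)}[\Mor_e(\PP^1,Z)]$, since $\Mor_e(\PP^1,Z)$ has dimension $\mu-1$ and also dominates $\mathcal K$.
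\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} M. Bilu and T. Browning, A motivic circle method. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{58} (2025), 1179--1242.

\bibitem{Birch} B. J. Birch, Forms in many variables. \emph{Proc. Roy. Soc. Ser. A} \textbf{265} (1962), 245--263.

\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, Stable irrationality of quartic hypersurfaces. arXiv:2611.15702.

\bibitem{Bon} M. Bondarko, Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general). \emph{J. K-Theory} \textbf{6} (2010), 387--504.

\bibitem{Burel} A. Burel, Equidistribution of curves in hypersurfaces of low degree. arXiv:2611.17120.

\bibitem{Chatz} A. Chatzistamatiou, Motives of hypersurfaces of very small degree. \emph{Proc. Amer. Math. Soc.} \textbf{138} (2010), 435--444.

\bibitem{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}. Springer, 2019.

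\bibitem{dJS1} A. J. de Jong and J. Starr, Low degree complete intersections are rationally simply connected. Preprint, 2006.

\bibitem{dJS2} A. J. de Jong and J. Starr, Divisor classes and the virtual canonical bundle for genus zero maps. In \emph{Geometry over nonclosed fields}, Springer, 2017.

\bibitem{Elkik} R. Elkik, Singularit\'es rationnelles et d\'eformations. \emph{Invent. Math.} \textbf{47} (1978), 139--147.

\bibitem{ELV} H. Esnault, M. Levine and E. Viehweg, Chow groups of projective varieties of very small degree. \emph{Duke Math. J.} \textbf{87} (1997), 29--58.

\bibitem{GS} H. Gillet and C. Soul\'e, Descent, motives and $K$-theory. \emph{J. reine angew. Math.} \textbf{478} (1996), 127--176.

\bibitem{GHL} J. Glas and M. Hase-Liu, Terminal singularities of the moduli space of curves on low degree hypersurfaces and the circle method. arXiv:2412.14923.

\bibitem{HL1} M. Hase-Liu, Birch's theorem over function fields with quadratically many variables. arXiv:2608.27285.

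\bibitem{HL2} M. Hase-Liu, The asymptotic in Waring's problem over function fields beyond twice the degree. arXiv:2609.11888.

\bibitem{Hot} J. Hotchkiss, The rationality problem for hypersurfaces of degree at least five. arXiv:2610.10509.

\bibitem{Katz} N. M. Katz, Estimates for ``singular'' exponential sums. \emph{Int. Math. Res. Not.} (1999), no.~16, 875--899.

\bibitem{Laumon} G. Laumon, Transformation de Fourier homog\`ene. \emph{Bull. Soc. Math. France} \textbf{131} (2003), 527--551.

\bibitem{Lee} S. A. Lee, Birch's theorem in function fields. arXiv:1109.4953.

\bibitem{Mus} M. Musta\c t\u a, Jet schemes of locally complete intersection canonical singularities. \emph{Invent. Math.} \textbf{145} (2001), 397--424.

\bibitem{Otw} A. Otwinowska, Remarques sur les groupes de Chow des hypersurfaces de petit degr\'e. \emph{C. R. Acad. Sci. Paris} \textbf{329} (1999), 51--56.

\bibitem{Peyre} E. Peyre, Beyond heights: slopes and distribution of rational points. In \emph{Arakelov geometry and Diophantine applications}, Lecture Notes in Math. 2276, Springer, 2021.

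\bibitem{Pugin} T. Pugin, \emph{An algebraic circle method}. PhD thesis, Columbia University, 2011.

\bibitem{Saito} M. Saito, Mixed Hodge modules. \emph{Publ. Res. Inst. Math. Sci.} \textbf{26} (1990), 221--333.

\bibitem{Sawin} W. Sawin, The asymptotic in Waring's problem over function fields via a singular locus in the circle method. \emph{Geom. Funct. Anal.} \textbf{36} (2026), 642--706.

\bibitem{Starr} J. Starr, The Kodaira dimension of spaces of rational curves on low degree hypersurfaces. arXiv:math/0305432.

\end{thebibliography}

\end{document}
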